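\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\define}[1]{\emph{#1}}
\renewcommand{\subset}{\subseteq}
\newcommand{\Nb}{\mathrm{N}}
\newcommand{\card}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\Ball}{Ball}

\begin{document}

\title{Baire measurable equidecompositions and Borel matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Marks and Unger proved that a locally finite bipartite Borel graph has a
  Borel perfect matching on a comeager set if the surplus in Hall's condition
  is proportional to the size of each finite set. We require only a surplus
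  proportional to the size of the boundary, and we show that the one remaining
  obstruction is a parity condition on the two-ended components. It follows
  that equidecomposable Borel sets are equidecomposable using pieces with the
  Baire property, provided the associated graph has no components resembling
  a line. In particular, for every $n \geq 1$, equidecomposable bounded
  subsets of $\R^n$ with the Baire property are equidecomposable using pieces
  with the Baire property. We also prove the conjecture of Bernshteyn, Bowen,
  and Weilacher that no meager set needs to be discarded in the Marks--Unger
  theorem when the bipartition is Borel and the asymptotic separation index
  is finite.
\end{abstract}

\maketitle

\section{Introduction}

The Banach--Tarski paradox and Laczkovich's squaring of the
circle~\cite{L90} were both first proved with the axiom of choice, and in both
cases it was later shown that the pieces can have the Baire property. This is
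due to Dougherty and Foreman~\cite{DF} for the paradox, and to Grabowski,
M\'ath\'e, and Pikhurko~\cite{GMP} for the circle. Marks and
Unger~\cite[Theorem 1.1]{MU} found a general reason for the first of these
results: every paradoxical action by Borel automorphisms of a Polish space is
paradoxical using pieces with the Baire property. They also showed that the
same statement about arbitrary equidecompositions is false. Their
counterexample comes from a graph whose components are bi-infinite lines.

We show that every counterexample must involve components resembling lines.
Call a connected locally finite graph \define{narrow} if it has two ends and
there is a $k$ such that every finite set of vertices is contained in a finite
set with at most $k$ edges leaving it. If $\Gamma$ acts on $X$, $S \subset
\Gamma$ is finite, and $A, B \subset X$, let $G(S,A,B)$ be the bipartite graph
on $(\{0\} \times A) \cup (\{1\} \times B)$ in which $(0,x)$ is adjacent to
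$(1,y)$ when $y \in S \cdot x$.

\begin{thm}\label{equidec}
  Let $\Gamma$ act by Borel automorphisms on a Polish space $X$, and let $A, B
  \subset X$ be Borel sets which are equidecomposable using elements of a
  finite set $S \subset \Gamma$. If no component of $G(S,A,B)$ is narrow, then
  $A$ and $B$ are equidecomposable using elements of $SS^{-1}S$ and pieces
  with the Baire property.
\end{thm}

A paradoxical decomposition gives a graph without narrow components, so
Theorem~\ref{equidec} contains the theorem of Marks and Unger. It applies
equally well to amenable actions, where narrow components can often be removed
by enlarging $S$.

\begin{cor}\label{euclid}
  Let $n \geq 1$ and let $\Gamma$ be a group of homeomorphisms of $\R^n$
  containing the translations. If two bounded subsets of $\R^n$ with the Baire
  property are $\Gamma$-equidecomposable, then they are
  $\Gamma$-equidecomposable using pieces with the Baire property.
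\end{cor}

Thus Baire measurable circle squaring follows from the statement of
Laczkovich's theorem, without reference to its proof. For the isometry group
with $n \geq 3$ and sets with nonempty interior, Corollary~\ref{euclid} is in
\cite{DF}. For translations it was known for sets of positive measure whose
boundaries have upper box dimension less than $n$~\cite{GMP}, and if such sets
are Borel then the pieces can be Borel~\cite{MU2}. The corollary makes no
assumption on the boundary. It is a Baire category counterpart of Gardner's
conjecture on measurable equidecompositions, for which the positive results
of~\cite{CS} and~\cite{BKS2} assume that the sets are uniformly distributed.

As in~\cite{MU}, we obtain equidecompositions from perfect matchings. Let $G$
be a locally finite graph with bipartition $\{B_0,B_1\}$. The hypothesis
of~\cite[Theorem 1.3]{MU} is that for some $\epsilon > 0$,
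\begin{equation}\label{volume}
  \card{\Nb(F)} \geq (1+\epsilon)\card{F}
\end{equation}
for all finite subsets $F$ of $B_0$ or of $B_1$. Let $\partial F$ be the set of
vertices in $\Nb(F)$ which also have a neighbor outside $F$. We say that $G$
satisfies the \define{boundary Hall condition} if for some $\epsilon > 0$ and
all such $F$,
\begin{equation}\label{boundary}
  \card{\Nb(F)} \geq \card{F} + \epsilon\card{\partial F}.
\end{equation}

A perfect matching of a two-ended component can be viewed as a flow from $B_0$
to $B_1$, and so it has a \define{flux} from one end to the other. Only
finitely many fluxes are possible, and we call the component \define{even} if
their number is even. An \define{orientation} of a two-ended component is a
bijection between its two ends and the two sides of its bipartition. These
notions are made precise in Section~\ref{defns}.

\begin{thm}\label{matching}
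  Let $G$ be a locally finite bipartite Borel graph on a Borel subset of a
  Polish space, and suppose that $G$ satisfies the boundary Hall condition.
  The following are equivalent.
  \begin{enumerate}
  \item[(i)] $G$ has a Borel perfect matching on a comeager invariant Borel
  set.
  \item[(ii)] There is a comeager invariant Borel set in which the even
  components have a Borel orientation.
  \end{enumerate}
  Both statements hold if $G$ has no narrow component.
\end{thm}

The bipartition need not be Borel here. Condition~\eqref{volume}
implies~\eqref{boundary} with the constant $\epsilon/(1+\epsilon)$, because
$\partial F \subset \Nb(F)$. It also implies that at least $\epsilon\card{U}$
edges leave each finite set $U$, which excludes narrow components. So
Theorem~\ref{matching} contains \cite[Theorem 1.3]{MU}. The gain is
that~\eqref{boundary} does not force the graph to be nonamenable. In fact,
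\emph{every} bipartite graph of bounded degree with a perfect matching
satisfies~\eqref{boundary} once we join its vertices at distance $3$
(Lemma~\ref{cube}). We cannot take $\epsilon = 0$ in~\eqref{boundary}, even for
one-ended graphs, as we show at the end of Section~\ref{sec:baire}.

Counting edges shows that a $d$-regular bipartite graph
satisfies~\eqref{boundary} with $\epsilon = 1/d$. Hence the regular graphs
without Baire measurable perfect matchings found by Laczkovich~\cite{L88} and
by Conley and Kechris~\cite{CK} are accounted for by the failure of (ii). We
also recover the theorem of Bowen, Poulin, and Zomback~\cite{BPZ} that
one-ended regular bipartite Borel graphs satisfy (i). Bowen, Conley, and
Weilacher~\cite{BCW} proved (i) for all regular bipartite Borel graphs of odd
degree. Those papers follow Bowen, Kun, and Sabok~\cite{BKS} in rounding a
Borel fractional perfect matching, which regularity supplies. In
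Theorems~\ref{equidec} and~\ref{matching}, no definable fractional matching is
given. See also~\cite{CM} for acyclic graphs, and~\cite{KL} for a nonbipartite
version of \cite[Theorem 1.3]{MU}.

Our last theorem keeps the hypothesis~\eqref{volume} and strengthens the
conclusion. Conley, Jackson, Marks, Seward, and Tucker-Drob introduced the
asymptotic separation index of a locally finite Borel graph, and showed that
it is at most $1$ on a comeager set~\cite[Theorem 4.8]{CJMST}. Bernshteyn,
Bowen, and Weilacher conjectured the following generalization of the
Marks--Unger theorem~\cite[Conjecture 1.12]{BBW}.

\begin{thm}\label{borel}
  Let $G$ be a locally finite Borel graph of finite asymptotic separation
  index with a Borel bipartition $\{B_0,B_1\}$, and let $\epsilon > 0$.
  If~\eqref{volume} holds for all finite $F \subset B_0$, then $G$ has a Borel
  matching covering $B_0$. If it also holds for all finite $F \subset B_1$,
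  then $G$ has a Borel perfect matching.
\end{thm}

They proved this with $1+\epsilon$ replaced by a sufficiently large absolute
constant, or by $2$ when the index is at most $1$~\cite[Theorem 1.11]{BBW}.
The proof of Theorem~\ref{borel} is in Section~\ref{sec:borel}, and does not
depend on Sections~\ref{sec:baire} and~\ref{sec:equidec}.

\section{Definitions}\label{defns}

Graphs are simple and locally finite unless we say otherwise. We write $\Nb(F)$
or $\Nb_G(F)$ for the set of vertices outside $F$ with a neighbor in $F$, and
$\Ball(x,r)$ for the closed ball in the graph metric $d$. The graph $G^{\leq
r}$ joins distinct vertices at distance at most $r$. An \define{invariant} set
is a union of components. An edge is \define{inside} a set if both its
endpoints belong to the set. We use Hall's theorem for locally finite
bipartite graphs: there is a perfect matching if and only if $\card{\Nb(F)}
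\geq \card{F}$ for every finite $F$ contained in one side.

For a set $U$ of vertices, $\delta U$ is the set of edges with exactly one
endpoint in $U$. We call that endpoint \define{inner}. A \define{cut} of a
component $C$ is a set $U \subset C$ such that $\delta U$ is finite, and
$\nu(U)$ is the largest number of pairwise disjoint edges in $\delta U$. The
cuts of $C$ form a countable algebra of sets. A cut $U$ has finitely many
connected components, and each of them is a cut $U'$ with $\delta U' \subset
\delta U$. A \define{bond} is a cut $U$ such that $U$ and $C \setminus U$ are
nonempty and connected.

The \define{number of ends} of $C$ is the supremum of the number of infinite
components of $C \setminus D$ over finite sets $D$. Equivalently, it is the
supremum of the sizes of finite families of disjoint infinite cuts. If $C$ has
at most one end, then every cut is finite or cofinite. If $C$ has two ends, we
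call the cuts which are neither finite nor cofinite \define{halves}. Modulo
finite sets there are exactly two halves. These two classes are the
\define{ends} of $C$, and we say that a half \define{contains} the end it
represents. Let $k_C$ be the least value of $\card{\delta W}$ over all halves
$W$ if $C$ has two ends, and let $k_C = 0$ otherwise.

Suppose $C$ is bipartite with sides $B_0$ and $B_1$. For a set $M$ of edges and
a cut $U$, let $\varphi_M(U)$ be the number of edges of $M \cap \delta U$ with
inner endpoint in $B_1$, minus the number with inner endpoint in $B_0$. Then
$\varphi_M$ is finitely additive, $\varphi_M(C) = 0$, and $\card{\varphi_M(U)}
\leq \card{\delta U}$. A \define{flux} of $C$ is a function $\varphi_P$ where
$P$ is a perfect matching of $C$. For every flux $\varphi$ and finite set $U$,
\[
  \varphi(U) = \card{U \cap B_1} - \card{U \cap B_0} = -\varphi(C \setminus U).
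\]
So a component with at most one end has at most one flux. In a two-ended
component a flux is determined by its value on any one half, and hence there
are finitely many fluxes.

Given an orientation of a two-ended component, we order its fluxes by their
values on a half $W$ containing the end assigned to $B_1$. This linear order
does not depend on $W$. It also does not depend on the names of the sides,
since exchanging the names replaces $\varphi_P$ by $-\varphi_P$ and $W$ by $C
\setminus W$. The other orientation gives the reverse order.

We refer to~\cite{K} for descriptive set theory. If the vertex set $V$ of a
Borel graph is a Borel subset of a Polish space $X$, we call $Y \subset V$
\define{comeager} when $V \setminus Y$ is meager in $X$. A cut other than
$\emptyset$ and $C$ is coded by the finite set $\delta U$ with its inner
endpoints marked. By the Lusin--Novikov theorem, quantifying over the vertices,
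finite sets, or cuts in the component of a vertex preserves Borelness, and
witnesses can be chosen in a Borel way. A choice of orientations is
\define{Borel} if the set of pairs $(x,W)$, where $W$ is a half containing the
end assigned to the side of $x$, is Borel. When the bipartition is not Borel,
we evaluate statements about the component of $x$ by naming the side of $x$ as
$B_0$. The statement that some flux has value $j$ on a cut $W$ is then Borel in
$(x,W,j)$. Indeed, by compactness it says that for every $r$ some finite
matching $M$ covering $\Ball(x,r)$ has $\varphi_M(W) = j$.

Finally, $A$ and $B$ are \define{equidecomposable using elements of $S$} if
there is a partition $\{A_\gamma : \gamma \in S\}$ of $A$, with empty pieces
allowed, such that the sets $\gamma \cdot A_\gamma$ partition $B$. This holds
exactly when $G(S,A,B)$ has a perfect matching. When we say that the pieces
have the Baire property, we mean both the $A_\gamma$ and the $\gamma \cdot
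A_\gamma$.

\section{Baire measurable matchings}\label{sec:baire}

We keep the inductive scheme of~\cite{MU}. At each stage we match a very sparse
set of vertices, using edges which could each be added on their own, and we
must show that they can all be added together. There are two new points. We
compare the number of new edges with the boundary of a set, where~\cite{MU}
compares it with the size of the set. And in two-ended components, we require
all of our choices to be compatible with a single flux.

The first lemma is \cite[Lemma 3.1]{MU} with radii that depend on the vertex,
and it is proved in the same way.

\begin{lemma}\label{sparse}
  Let $G$ be a Borel graph on a Borel subset $V$ of a Polish space $X$, and let
  $R_n \colon V \to \N$ be Borel for $n \in \N$. There are Borel sets $A_n
  \subset V$ whose union is comeager and invariant, such that for each $n$ the
  balls $\Ball(x,R_n(x))$ for $x \in A_n$ are pairwise disjoint.
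\end{lemma}

\begin{proof}
Adding isolated vertices, we may assume $V = X$. Fix a countable basis of
nonempty open sets. For $n, r \in \N$ and a basic open set $O$, let
\[
  E(n,r,O) = \{x : R_n(x) = r \text{ and } \Ball(x,2r) \cap O = \{x\}\}.
\]
This Borel set has the disjointness property required of $A_n$. For each fixed
$n$ these sets cover $X$, since balls are finite.

By the Feldman--Moore theorem, the components of $G$ are the orbits of a
countable group $\Delta$ of Borel automorphisms. List as $(g_n,O_n)$ all pairs
consisting of an element of $\Delta$ and a basic open set. By the Baire
category theorem there is a set $A_n'$ of the form $E(n,r,O)$ such that
$g_n(A_n') \cap O_n$ is nonmeager. Let $A' = \bigcup_n A_n'$. For each $g \in
\Delta$ the Borel set $g(A')$ is nonmeager in every basic open set, and so is
comeager. Take $A_n = A_n' \cap \bigcap_{g \in \Delta} g(A')$.
\end{proof}

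We next identify the sets on which Hall's condition has to be checked.

\begin{defn}
  If a component $C$ has at most two ends, its \define{test sets} are its
  bonds. Otherwise, its test sets are its nonempty finite connected subsets and
  their complements in $C$.
\end{defn}

Suppose $C$ is bipartite and we have fixed a flux $\varphi$ of $C$. A perfect
matching $P$ of $C$ is \define{admissible} if $\varphi_P$ agrees with $\varphi$
on the test sets. This is automatic unless $C$ has exactly two ends. Given a
matching $M$ in $C$, call an edge \define{free} if neither of its endpoints is
covered by $M$. A cut $U$ \define{obstructs} $M$ if every free edge of $\delta
U$ has its inner endpoint in $B_1$, and $\varphi(U) < \varphi_M(U)$. Say that
an edge \define{touches} $\delta U$ if it shares a vertex with an edge of
$\delta U$. Whether $U$ obstructs $M$ depends only on the edges of $M$ that
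touch $\delta U$.

\begin{lemma}\label{extension}
  A matching $M$ in $C$ extends to an admissible perfect matching if and only
  if no test set obstructs $M$.
\end{lemma}

\begin{proof}
Direct the free edges from $B_0$ to $B_1$ and put $\psi = \varphi - \varphi_M$.
Then $U$ obstructs $M$ exactly when no free edge is directed out of $U$ and
$\psi(U) < 0$. Note that $\psi(\{x\})$ is $0$ if $M$ covers $x$, is $1$ for the
other $x \in B_1$, and is $-1$ for the other $x \in B_0$.

If $P \supseteq M$ is admissible and no free edge is directed out of the test
set $U$, then $\psi(U) = \varphi_{P \setminus M}(U) \geq 0$, since the edges of
$P \setminus M$ are free. This proves one direction.

For the converse, suppose first that $C$ has more than two ends and that $M$
does not extend. By Hall's theorem there is a finite set $F \subset B_i$ of
uncovered vertices with fewer than $\card{F}$ uncovered neighbors. Let $U$
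consist of $F$ and these neighbors. If $i = 0$, no free edge is directed out of
$U$ and $\psi(U) < 0$, so some component of $U$ obstructs $M$. If $i = 1$, no
free edge is directed into $U$ and $\psi(U) > 0$, so the complement of some
component of $U$ obstructs $M$.

Now suppose that $C$ has at most two ends and that no bond obstructs $M$. Then
no cut obstructs $M$. For if one did, then so would one of its components $U$.
Since $\psi(C) = 0$, some component $D$ of $C \setminus U$ would have $\psi(D)
> 0$, and $C \setminus D$ would be a bond obstructing $M$.

We use the following case of Gale's theorem~\cite{Ga}. Suppose the vertices of
a finite directed multigraph have integer demands with sum $0$, and that every
set of vertices with no edge directed out of it has nonnegative total demand.
Then there is a nonnegative integer flow whose net inflow at each vertex is its
demand.

Fix $x \in C$ and $r \in \N$. Collapse each component of $C \setminus
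\Ball(x,r)$ to a single vertex, keep the free edges that meet $\Ball(x,r)$, and
use $\psi$ for the demands. As no cut obstructs $M$, Gale's theorem gives a
flow. At an uncovered vertex of $\Ball(x,r)$ the free edges all point in or all
point out, so one of them has flow $1$ and the others have flow $0$. Let $P_r$
consist of $M$ and the edges with flow $1$. Each vertex of $\Ball(x,r)$ lies on
exactly one edge of $P_r$. If $U$ is a cut with $\delta U$ inside $\Ball(x,r)$,
then $U$ splits none of the collapsed sets, and so $\varphi_{P_r}(U) =
\varphi_M(U) + \psi(U) = \varphi(U)$. A pointwise limit of a subsequence of the
$P_r$ is therefore an admissible perfect matching extending $M$.
\end{proof}

The boundary Hall condition is used only in the following lemma. It says that a
large obstruction must be touched by many edges of the matching.

\begin{lemma}\label{surplus}
  Suppose $C$ satisfies~\eqref{boundary} with $0 < \epsilon \leq 1$. If a test
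  set $U$ obstructs $M$, and exactly $t$ edges of $M$ touch $\delta U$, then
  $\epsilon\nu(U) \leq 9(t + k_C)$.
\end{lemma}

\begin{proof}
Suppose that $D \subset C$ is finite or cofinite, that $Z \subset C$ is finite,
and that every edge of $\delta D$ disjoint from $Z$ has its inner endpoint in
$B_1$. We claim that
\begin{equation}\label{estimate}
  \varphi(D) \geq \epsilon\nu(D) - 2\card{Z}.
\end{equation}
The cofinite case follows from the finite case by taking complements and
exchanging the sides. So let $D$ be finite, and put $F = (D \cap B_0) \setminus
Z$ and $E = (D \cup Z) \cap B_1$. Then $\Nb(F) \subset E$. There are at least
$\nu(D) - \card{Z}$ pairwise disjoint edges of $\delta D$ which avoid $Z$. Their
inner endpoints lie in $E$ and have neighbors outside $F$, so each lies in
$\partial F$ or in $E \setminus \Nb(F)$. Hence
\[
  \varphi(D) + \card{Z} \geq \card{E} - \card{F}
  \geq \epsilon\card{\partial F} + \card{E \setminus \Nb(F)}
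  \geq \epsilon(\nu(D) - \card{Z}),
\]
which gives~\eqref{estimate}.

Now let $Z$ consist of the $2t$ endpoints of the edges of $M$ touching $\delta
U$. The edges of $\delta U$ disjoint from $Z$ are free, so their inner endpoints
are in $B_1$. Also $\varphi(U) < \varphi_M(U) \leq t$. If $U$ is finite or
cofinite, \eqref{estimate} gives $\epsilon\nu(U) \leq 5t$.

Otherwise $C$ has two ends and $U$ is a half. Choose a half $W$ with
$\card{\delta W} = k_C$. Replacing $W$ by its complement if necessary, we may
assume that $U \cap W$ is finite and $U \cup W$ is cofinite. An edge not in
$\delta W$ belongs to $\delta U$ if and only if it belongs to $\delta(U \cap
W)$ or to $\delta(U \cup W)$, and its inner endpoint is then the same. So
$\nu(U \cap W) + \nu(U \cup W) \geq \nu(U) - k_C$. Moreover, \eqref{estimate}
applies to both $U \cap W$ and $U \cup W$ once we add to $Z$ an endpoint of each
edge of $\delta W$. We obtain
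\[
  t > \varphi(U) = \varphi(U \cap W) + \varphi(U \cup W) - \varphi(W)
  \geq \epsilon(\nu(U) - k_C) - 4(2t + k_C) - k_C.
\]
Thus $\epsilon\nu(U) \leq 9t + 6k_C$.
\end{proof}

In the other direction, a sparse set of vertices can only be close to a small
part of the boundary of a test set. Say that $x$ is \define{near} $U$ if
$\Ball(x,1)$ contains an endpoint of an edge of $\delta U$. The next lemma holds
in every locally finite Borel graph. Its first case is a variant of the fact,
due to Thomassen and Woess~\cite{TW}, that an edge lies in the boundary of only
finitely many bonds with a given number of boundary edges. The other cases use
the counting of branch points familiar from Burton and Keane~\cite{BK}.

\begin{lemma}\label{thin}
  Let $G$ be a Borel graph on $V$ and let $K \geq 1$ be an integer. There is a
  Borel function $R^K \colon V \to \{2,3,\ldots\}$ with the following property.
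  If $U$ is a test set, $T$ is a set of at least two vertices near $U$, and the
  balls $\Ball(x,R^K(x))$ for $x \in T$ are pairwise disjoint, then $\nu(U)
  \geq K\card{T}$.
\end{lemma}

\begin{proof}
We work in a component $C$. In each of three cases, $R^K(x)$ will be the least
$R \geq 2$ with a certain property. The properties only quantify over finite
sets and cuts, so $R^K$ will be Borel.

\emph{Case 1: $C$ has at most two ends.} We claim that for each $x$ there is an
$R \geq 2$ such that whenever $x$ is near a bond $U$, either $K$ disjoint edges
of $\delta U$ are inside $\Ball(x,R)$, or all edges of $\delta U$ are.

If not, take a counterexample $U_R$ for each $R$, and pass to a subsequence
converging pointwise to a set $W \subset C$. Then $x$ is near $W$, so $\delta W
\neq \emptyset$. There are no $K$ disjoint edges in $\delta W$, so $\delta W$
is finite by local finiteness. Hence $\delta W \subset \delta U_R$ for all large
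$R$ in the subsequence. As $U_R$ and $C \setminus U_R$ are connected, $W$ must
be one of these two sets. So $\delta U_R = \delta W$, which is inside
$\Ball(x,R)$ for large $R$. This contradiction proves the claim and defines
$R^K(x)$.

Given $U$ and $T$, the second alternative fails at each $x \in T$, because the
ball around another point of $T$ contains an endpoint of an edge of $\delta U$.
So each of the $\card{T}$ disjoint balls has $K$ disjoint edges of $\delta U$
inside it.

For the remaining cases, call a finite connected set $D$ a \define{$j$-fork} if
$C \setminus D$ has at least $j$ infinite components. If $j \geq 3$, $m \geq
1$, and $D_1, \ldots, D_m$ are disjoint $j$-forks, then
\begin{equation}\label{forks}
  C \setminus (D_1 \cup \dots \cup D_m) \text{ has at least } m(j-2)+2
  \text{ infinite components.}
\end{equation}
To see this, collapse each $D_i$ and each component of $C \setminus \bigcup_i
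D_i$ to a vertex, and mark the vertices coming from infinite components. In the
resulting finite connected graph take a minimal subtree containing the marked
vertices. Removing $D_i$ separates the marked vertices into at least $j$
classes, so $D_i$ belongs to this tree and has degree at least $j$ in it. The
tree thus has at least $m(j-2)+2$ leaves, and all of them are marked.

\emph{Case 2: $C$ has $j$ ends, where $3 \leq j < \infty$.} Let $R^K(x)$ be the
least $R \geq 2$ such that $\Ball(x,R)$ contains a $j$-fork. By~\eqref{forks}
no two $j$-forks are disjoint, so there is no set $T$ as in the statement.

\emph{Case 3: $C$ has infinitely many ends.} Call a set $D \cup \Nb(D)$, where
$D$ is a $(2K+2)$-fork, a \define{hub}. We claim that for each $x$ there is an
$R \geq 2$ such that $\Ball(x,R)$ contains a hub, and whenever $x$ is near a
finite connected set $U$, one of the following holds.
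\begin{enumerate}
\item[(a)] There are $2K$ disjoint edges of $\delta U$ inside $\Ball(x,R)$.
\item[(b)] $U \cap \Ball(x,R)$ contains a hub.
\item[(c)] $U \subset W$ for some cut $W$ such that $W$ contains no hub and
$\delta W$ is inside $\Ball(x,R)$.
\end{enumerate}

All large balls contain a hub. So if the claim fails, there is a counterexample
$U_R$ for every large $R$, and as in Case 1 a subsequence converges to a set
$W$ with $\delta W$ finite and nonempty. If $W$ contains a hub, then $U_R$
satisfies (b) for large $R$ in the subsequence. Suppose it does not. For large
$R$ in the subsequence, $U_R$ agrees with $W$ on the endpoints of the edges of
$\delta W$. So $U_R$ meets $W$, and no edge of $\delta W$ is inside $U_R$. Since
$U_R$ is connected, $U_R \subset W$ and (c) holds. This proves the claim and
defines $R^K(x)$.

Now let $U$ and $T$ be given. Taking a complement does not change $\delta U$, so
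we may assume that $U$ is finite and connected. Suppose (c) holds at some $x
\in T$, and let $x'$ be another point of $T$. The ball $\Ball(x',R^K(x'))$ is
connected, meets $U \subset W$, and contains no endpoint of an edge of $\delta
W$. It is therefore contained in $W$, which is impossible because it contains a
hub.

So (a) or (b) holds at every point of $T$. If (a) holds for at least half of
them, then $\nu(U) \geq K\card{T}$. Otherwise $U$ contains $m \geq \card{T}/2$
disjoint hubs $D_i \cup \Nb(D_i)$. By~\eqref{forks}, $C \setminus \bigcup_i
D_i$ has at least $2Km$ infinite components. Each of them contains a neighbor of
some $D_i$, which is in $U$, and also a vertex outside the finite set $U$. So
each has an edge of $\delta U$ inside it, and $\nu(U) \geq 2Km \geq K\card{T}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matching}]
Assume (i), and let $P$ be the matching. The two orientations of an even
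component order its fluxes in opposite ways, so exactly one of them puts
$\varphi_P$ in the upper half of the order. Choosing this orientation proves
(ii).

Assume (ii), and restrict $G$ to the set it provides. We may suppose
that~\eqref{boundary} holds with $\epsilon \leq 1$. Every component has a flux
by Hall's theorem. In an even component, fix the largest flux in the order given
by its orientation. In any other two-ended component, fix the middle flux, which
is the same for both orientations. In the remaining components all fluxes agree
on the test sets, so the choice does not matter. Thus the values of the chosen
fluxes on test sets are Borel, and admissibility does not depend on the names of
the sides. By Lemma~\ref{extension}, if $M$ is a Borel matching, then the set of
edges $e$ for which $M \cup \{e\}$ extends to an admissible perfect matching in
the component of $e$ is Borel.

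For a component $C$ let
\[
  K_n(C) = \lceil 2^{n+1} \cdot 18(k_C+1)/\epsilon \rceil,
\]
so that $\sum_n 1/K_n(C) \leq \epsilon/18$. For $x \in C$ let $R_n(x) =
R^{K_n(C)}(x)$, and let $A_n$ be the sets that Lemma~\ref{sparse} gives for
these functions.

We construct Borel matchings $\emptyset = M_{-1} \subset M_0 \subset M_1 \subset
\cdots$ such that $M_n$ covers $A_n$ and extends to an admissible perfect
matching in every component. Their union will be a Borel perfect matching on
$\bigcup_n A_n$. Given $M_{n-1}$, choose in a Borel way, for each $x \in A_n$
not yet covered, an edge $e_x$ at $x$ such that $M_{n-1} \cup \{e_x\}$ extends
to an admissible perfect matching in the component of $x$. Let $M_n$ be
$M_{n-1}$ together with all of these edges. It is a matching, since the balls
$\Ball(x,R_n(x))$ for $x \in A_n$ are disjoint.

Suppose toward a contradiction that $M_n$ has no admissible extension in some
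component $C$, and write $K_m = K_m(C)$. By Lemma~\ref{extension}, some test set
$U \subset C$ obstructs $M_n$. For $m \leq n$ let $T_m$ be the set of points of
$A_m$ near $U$. If an edge $e_x$ added at stage $m$ touches $\delta U$, then $x
\in T_m$. So at most $\sum_{m \leq n} \card{T_m}$ edges of $M_n$ touch $\delta
U$. Lemma~\ref{thin} gives
\begin{equation}\label{few}
  \card{T_m} \leq \max\{1, \nu(U)/K_m\}.
\end{equation}
Hence, by Lemma~\ref{surplus},
\[
  \epsilon\nu(U) \leq 9(n+1+k_C) + 9\nu(U)\sum_{m \leq n} \frac{1}{K_m}
  \leq 9(n+1+k_C) + \frac{\epsilon}{2}\nu(U).
\]
It follows that $\nu(U) \leq 18(n+1+k_C)/\epsilon < K_n$, and so $\card{T_n}
\leq 1$ by~\eqref{few}. Thus at most one edge of $M_n \setminus M_{n-1}$ touches
$\delta U$. But then $U$ already obstructs either $M_{n-1}$ or one of the
matchings $M_{n-1} \cup \{e_x\}$, contradicting Lemma~\ref{extension}. This
proves (i).

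To finish, we show that the two-ended components which are not narrow always
have a Borel orientation. Let $C$ be such a component and let $\xi$ be one of
its ends. Consider the halves $W$ which contain $\xi$ and have $\card{\delta W}
= k_C$. This family is nonempty and countable. It is closed under finite
intersections, because $W \cap W'$ and $W \cup W'$ are halves and
\[
  \card{\delta(W \cap W')} + \card{\delta(W \cup W')} \leq
  \card{\delta W} + \card{\delta W'}.
\]
So its intersection $W_\xi$ is the intersection of a decreasing sequence from
the family, and $\card{\delta W_\xi} \leq k_C$.

If $W_\xi$ were empty for both ends, then every finite set would be disjoint
from such a half for each end. The complement of the union of these two halves
is finite and has at most $2k_C$ edges leaving it, so $C$ would be narrow. Hence
the endpoints of the edges in the two sets $\delta W_\xi$ form a nonempty finite
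subset of $C$, defined in a Borel way. Let $x$ be its least element in a Borel
linear order. Choose a half of $C$ as a Borel function of $x$, and assign the
end it contains to the side of $x$.
\end{proof}

Hall's condition cannot replace~\eqref{boundary}, even when every component has
one end (compare \cite[Example 3.1]{BKS}). Let $L$ be Laczkovich's graph. It is
a $2$-regular acyclic Borel graph on a Polish space $X$ with a Borel bipartition
$\{L_0,L_1\}$, and it has no Borel perfect matching on a comeager invariant
Borel set; see~\cite{L88} and \cite[Section 5]{MU}. Put a copy of $L$ on each
level of $X \times \N$, and join $(x,n)$ to $(x,n+1)$ when $x \in L_{n \bmod
2}$. Each component is a half-plane of the hexagonal lattice, so it is bipartite
and one-ended, and it has a perfect matching. A perfect matching sends at most
one vertex of each bottom line upward, since between two such vertices there
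would be more points of $L_1$ than of $L_0$. It therefore gives each bottom line
either a perfect matching or a distinguished vertex. So a Borel perfect matching
on a comeager invariant Borel set would yield one for $L$.

\section{Equidecomposability}\label{sec:equidec}

In~\cite{MU}, Hall's condition is amplified to~\eqref{volume} by enlarging the
set of group elements, and this relies on the action being paradoxical. The
boundary Hall condition can be reached from any perfect matching.

\begin{lemma}\label{cube}
  Let $G$ be a bipartite graph with all degrees at most $b$ which has a perfect
  matching. Let $H$ join the pairs of vertices at distance $1$ or $3$ in $G$.
  Then $H$ satisfies~\eqref{boundary} with $\epsilon = b^{-3}$.
\end{lemma}

\begin{proof}
Let $F$ be a finite subset of one side and let $F' = \Nb_G(\Nb_G(F))$. Then $F
\subset F'$ since $G$ has no isolated vertices, and $\Nb_H(F) = \Nb_G(F')$. By
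Hall's condition for $G$,
\[
  \card{\Nb_H(F)} \geq \card{F'} = \card{F} + \card{F' \setminus F}.
\]
Suppose $y$ belongs to $\partial F$, computed in $H$. Then there is a walk $x_0,
\ldots, x_6$ in $G$ with $x_0 \in F$, $x_3 = y$, and $x_6 \notin F$. The first of
$x_2, x_4, x_6$ which is not in $F$ lies in $F' \setminus F$, and it is adjacent
to $y$ in $H$. Every $H$-neighbor of a vertex is reached from it by a $G$-walk
of length $3$, so degrees in $H$ are at most $b^3$. Hence $\card{\partial F}
\leq b^3\card{F' \setminus F}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equidec}]
The graph $G = G(S,A,B)$ is a Borel graph on a Borel subset of $\{0,1\} \times
X$. Its degrees are at most $\card{S}$ and it has a perfect matching $P$. Let
$H$ be as in Lemma~\ref{cube}, and note that $H \subset G(SS^{-1}S,A,B)$. The
graphs $G$ and $H$ have the same components and the same cuts, and hence each
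component has the same number of ends in both. Since $G \subset H$, a component
which is narrow in $H$ would be narrow in $G$.

By Theorem~\ref{matching}, $H$ has a Borel perfect matching on a comeager
invariant Borel set $Y$. Use $P$ outside $Y$. Order $SS^{-1}S$, and put $x \in
A_\gamma$ if $\gamma$ is the first element such that $(0,x)$ is matched to
$(1,\gamma \cdot x)$. The parts of $\{0\} \times A_\gamma$ and $\{1\} \times
\gamma \cdot A_\gamma$ lying in $Y$ are Borel, and the remaining parts are
meager. So all the pieces have the Baire property.
\end{proof}

Since the bipartition of $G(S,A,B)$ is Borel, an orientation is the same as a
choice of an end. So the proof allows narrow components, as long as an end of
each can be chosen in a Borel way.

To recover \cite[Theorem 1.1]{MU}, let $\Z/3\Z \times \Gamma$ act on $\{0,1,2\}
\times X$. As observed there, a paradoxical decomposition of $X$ amounts to an
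equidecomposition of $A = \{0\} \times X$ with $B = \{1,2\} \times X$ using a
set $S = \{1,2\} \times S_0$. We may assume that $S_0$ contains the identity.
Let $U$ be a finite set of vertices of $G(S,A,B)$, with $u_0$ vertices on the
side of $A$ and $u_1$ on the side of $B$. A perfect matching shows that $u_1 \leq
u_0 + \card{\delta U}$. The edges coming from the identity of $\Gamma$ show that
$2u_0 \leq u_1 + \card{\delta U}$. Hence $\card{U} \leq 5\card{\delta U}$, and no
component is narrow.

\begin{proof}[Proof of Corollary~\ref{euclid}]
Call the two sets $A$ and $B$. If either is meager, then so are all the pieces
of the given equidecomposition, and we are done. So suppose they differ by
meager sets from nonempty open sets $A^*$ and $B^*$. Choose a cube $Q = q +
[0,\ell)^n \subset A^*$ and a vector $v$ with $Q + v \subset B^*$. Choose
$\alpha, \beta \in (0,\ell)$ so that $\alpha, \beta, \ell$ are linearly
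independent over $\Q$. Let $\tau_\alpha, \tau_\beta \colon Q \to Q$ add $\alpha$
and $\beta$, respectively, to the first coordinate modulo $\ell$. These maps
generate a free action of $\Z^2$ on $Q$.

Let $e_1$ be the first standard basis vector, and let $S \subset \Gamma$ be a
finite set containing
\begin{enumerate}
\item[(a)] the elements used in the given equidecomposition,
\item[(b)] the translations by $v + \theta e_1$ for $\theta \in \{0, \alpha,
\alpha-\ell, \beta, \beta-\ell\}$, and
\item[(c)] finitely many translations whose images of $Q$ cover $B$.
\end{enumerate}
As $S$ generates a countable group of homeomorphisms, there is a comeager Borel
set $Y \subset \R^n$, invariant under this group, on which $A$ agrees with $A^*$
and $B$ agrees with $B^*$. The given equidecomposition restricts to one between
the meager sets $A \setminus Y$ and $B \setminus Y$, and to one between the
Borel sets $A \cap Y$ and $B \cap Y$. By Theorem~\ref{equidec}, it is enough to
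show that no component $C$ of $G(S, A \cap Y, B \cap Y)$ is narrow.

By (a), $C$ contains a vertex $(1,y)$, and then by (c) it contains a vertex
$(0,x)$ with $x \in Q \cap Y$. By (b), for every $z \in Q \cap Y$ the vertices
\[
  (0,z), \quad (1,\tau_\alpha(z) + v), \quad (0,\tau_\alpha(z))
\]
form a path, and similarly for $\tau_\beta$. So for each $j \in \N$ these paths
give a ray in $C$ through the vertices $(0,\tau_\alpha^i\tau_\beta^j(x))$, $i \in
\N$, and the rays for different $j$ are disjoint. A finite set containing the
initial vertices of $k$ of these rays has at least $k$ edges leaving it. Thus
$C$ is not narrow.
\end{proof}

\section{Borel matchings}\label{sec:borel}

A Borel graph $G$ has \define{asymptotic separation index at most $s$} if for
every $r$ its vertex set has a partition into Borel sets $X_0, \ldots, X_s$ such
that every component of each graph $G^{\leq r} \restriction X_i$ is finite. We
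call these components the \define{$r$-cells} of the partition. A set of diameter
at most $r$ meets at most $s+1$ of the $r$-cells.

We prove Theorem~\ref{borel} by reducing it to a statement about forests. The
reduction first builds a Borel fractional matching; compare the passage to
unbalanced multigraphs in \cite[Theorem 1.13]{BBW}. It then cancels cycles, as
in~\cite{BKS} and~\cite{BCW}. In those papers a null or meager set is discarded
to make the fractional matchings converge. We do not need them to converge,
because we keep only the intersection of their supports.

\begin{lemma}\label{forest}
  Let $G$ be a Borel graph of asymptotic separation index at most $s$ with a
  Borel bipartition $\{B_0,B_1\}$, and suppose that~\eqref{volume} holds for
  all finite $F \subset B_0$. Then there are $c > 1$ and an acyclic Borel graph
  $H \subset G$ with $\card{\Nb_H(F)} \geq c\card{F}$ for all finite $F \subset
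  B_0$.
\end{lemma}

\begin{proof}
Decreasing $\epsilon$, we may write $1+\epsilon = p/q$ with $p, q$ positive
integers. Let $F \subset B_0$ be finite. Apply Hall's theorem for finite graphs
to $p$ copies of each vertex of $F$ and $q$ copies of each vertex of $\Nb(F)$,
and divide by $p$. This gives nonnegative rational weights on the edges meeting
$F$ whose sum is $1$ at each vertex of $F$ and at most $1/(1+\epsilon)$ at each
vertex of $B_1$.

Choose an integer $L$ so large that $\eta = (s+1)/L < 1$ and
\[
  c = (1+\epsilon)\frac{1-\eta}{1+\eta} > 1.
\]
Take a partition into $2L$-cells. For a cell $D$ let $h_D(x) = \max\{0, 1 -
d(x,D)/L\}$, and let $h = \sum_D h_D$, so that $1 \leq h \leq s+1$. Choose in a
Borel way weights $w_D$ as above for the finite set $\{x \in B_0 : h_D(x) >
0\}$, and extend them by $0$ to the other edges. For an edge $xy$ with $x \in
B_0$, put
\[
  w(xy) = \sum_D \frac{h_D(x)}{h(x)} w_D(xy).
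\]
These weights sum to $1$ at each $x \in B_0$. Fix $y \in B_1$. Only the cells
within distance $L$ of $y$ contribute at $y$ or at its neighbors, and there are
at most $s+1$ of these. For each neighbor $x$ of $y$ we have $\card{h_D(x) -
h_D(y)} \leq 1/L$, and so $h(x) \geq h(y) - \eta$. Summing over those cells,
\[
  \sum_x w(xy) \leq \sum_D \frac{h_D(y) + 1/L}{h(y) - \eta} \sum_x w_D(xy)
  \leq \frac{h(y) + \eta}{h(y) - \eta} \cdot \frac{1}{1+\epsilon}
  \leq \frac{1}{c}.
\]

The intersection graph on the cycles of $G$ of any fixed length is a locally
finite Borel graph, and so has a Borel coloring with countably many
colors~\cite{KST}. Thus the cycles of $G$ can be partitioned into Borel families
$\mathcal{C}_0, \mathcal{C}_1, \ldots$, each consisting of disjoint cycles.

Let $w^0 = w$, and obtain $w^{n+1}$ from $w^n$ as follows. In each cycle of
$\mathcal{C}_n$ on which $w^n$ is positive, choose in a Borel way an edge of
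least weight $\theta$. Starting with this edge, alternately subtract and add
$\theta$ around the cycle, which has even length. The weights stay nonnegative,
their sum at each vertex is unchanged, and an edge of weight $0$ is never
altered again.

Let $H_n$ be the graph of edges on which $w^n$ is positive, and let $H =
\bigcap_n H_n$. No cycle of $\mathcal{C}_n$ is contained in $H_{n+1}$, so $H$ is
acyclic. For finite $F \subset B_0$, summing $w^n$ over the edges meeting $F$
gives $\card{F} \leq \card{\Nb_{H_n}(F)}/c$. The graphs $H_n$ decrease and only
finitely many edges meet $F$, so $\Nb_H(F) = \Nb_{H_n}(F)$ for large $n$.
\end{proof}

In a rooted tree we could match each vertex of $B_0$ to one of its children. We
cannot choose roots in a Borel way, but we can arrange that nearby vertices use
only $s+1$ different roots. The next lemma shows that this is enough when
degrees are at least $3$.

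\begin{lemma}\label{median}
  Let $H$ be an acyclic Borel graph of asymptotic separation index at most $s$
  with a Borel bipartition $\{B_0,B_1\}$. If every vertex of $B_0$ has degree at
  least $3$, then $H$ has a Borel matching covering $B_0$.
\end{lemma}

\begin{proof}
Let $m = (s+1)^3$ and take a partition into $(4m+4)$-cells. Let $\rho(x)$ be the
least element of the cell of $x$ in a Borel linear order. Then $\rho(x)$ is in
the component of $x$, and $\rho$ takes at most $s+1$ values on any ball of
radius $2m+2$.

Say that $x \in B_0$ \define{claims} a neighbor $y$ if $y$ is not on the path
from $x$ to $\rho(x)$. Every $x \in B_0$ claims at least two vertices. If $x$
claims a vertex that nothing else claims, match $x$ to the least such vertex. Let
$E$ be the set of the remaining vertices of $B_0$. No vertex claimed by an
element of $E$ has been used so far.

Let $x \in E$ claim distinct vertices $y'$ and $y''$. These are also claimed by
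vertices $x'$ and $x''$ different from $x$. Since $H$ is acyclic, the path from
$x$ to $\rho(x')$ begins with $x, y', x'$, and the path from $x$ to $\rho(x'')$
begins with $x, y'', x''$. The path from $x$ to $\rho(x)$ contains neither $y'$
nor $y''$. So any two of these three paths meet only in $x$. That is, $x$ is the
median of $\rho(x)$, $\rho(x')$, and $\rho(x'')$, and it is determined by these
three vertices. It follows that a ball of radius $2m$ contains at most $(s+1)^3 =
m$ points of $E$. Hence every component of $H^{\leq 2} \restriction E$ has at
most $m$ points, since a larger one would have $m+1$ points in such a ball.

If $F \subset E$ is finite and $F'$ is the set of vertices claimed by elements
of $F$, then the forest $H \restriction (F \cup F')$ has at least $2\card{F}$
edges, so $\card{F'} \geq \card{F}$. By Hall's theorem, the points of each
component of $H^{\leq 2} \restriction E$ can be matched to distinct vertices
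that they claim. The components are finite, so we can choose these matchings in
a Borel way. Different components have no common neighbors, so together these
matchings cover $E$ without conflict.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{borel}]
Let $G$ have asymptotic separation index at most $s$, and take $H$ and $c$ from
Lemma~\ref{forest}. Every vertex of $B_0$ has degree at least $2$ in $H$. Let $Z$
be the set of those of degree exactly $2$, and call the components of $H
\restriction (Z \cup B_1)$ \define{blocks}. If a block has at least $j \geq 1$
vertices in $Z$, then it contains a set $F \subset Z$ of size $j$ such that $F
\cup \Nb_H(F)$ is connected. This set spans a tree with $2j$ edges, so $j + 1 =
\card{\Nb_H(F)} \geq cj$ and $j \leq 1/(c-1)$. The blocks are therefore finite
and of bounded size.

Form a Borel graph $H'$ from $H$ by contracting each block to its least vertex in
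$B_1$. Then $H'$ is locally finite and acyclic, and one side of its bipartition
is $B_0 \setminus Z$. Each vertex of this side has degree at least $3$ in $H'$,
since by acyclicity its $H$-neighbors lie in different blocks. There is a $b$
such that adjacent vertices of $H'$ are at distance at most $b$ in $G$. So
$(H')^{\leq r} \subset G^{\leq br}$ for every $r$, and $H'$ has asymptotic
separation index at most $s$.

By Lemma~\ref{median}, $H'$ has a Borel matching covering $B_0 \setminus Z$. It
lifts to a Borel matching in $H$ which covers $B_0 \setminus Z$ and uses at most
one vertex of each block. Root each block at this vertex, or at its least vertex
in $B_1$ if none is used. Now match each $x \in Z$ to the neighbor of $x$ that is
farther from the root of its block. These neighbors are distinct and none of them
is a root, so we obtain a Borel matching covering $B_0$.

If~\eqref{volume} holds on both sides, we get Borel injections $f \colon B_0 \to
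B_1$ and $g \colon B_1 \to B_0$ along edges of $G$. The
Cantor--Schr\"oder--Bernstein construction gives a Borel bijection from $B_0$ to
$B_1$ which agrees at each point with $f$ or with $g^{-1}$. This is a Borel
perfect matching.
\end{proof}

\end{document}
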